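\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Dynamical Overhauser instability]{Dynamical Overhauser instability and a sharp stability criterion for the Hartree--Fock gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Overhauser showed that the Fermi sea of the electron gas never minimizes the Hartree--Fock energy. The Hartree--Fock dynamics near homogeneous states, however, has been analyzed rigorously only for small exchange terms. We treat exchange terms of any size, including the Coulomb one. For radially nonincreasing momentum distributions, we prove that the growing modes do not oscillate and that their number is the Morse index of the energy Hessian. We also prove that a growing mode implies nonlinear instability under Schwartz perturbations. It follows that the Coulomb Fermi sea is linearly and nonlinearly unstable at every density.
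\end{abstract}
\maketitle

\section{Introduction}

Consider the time-dependent Hartree--Fock equation for an extended Fermi gas,
\begin{equation}\label{HF}
i\partial_t\gamma=\big[-\tfrac12\Delta+w_1*(\rho_\gamma-\rho_b)-X_\gamma,\ \gamma\big].
\end{equation}
The density matrix $0\le\gamma(t)\le1$ acts on $L^2(\R^3;\mathbb C^n)$, where $n\ge1$ is the number of spin states. Its density is $\rho_\gamma(x)=\tr\gamma(x,x)$, and the exchange operator has kernel $X_\gamma(x,y)=w_2(x-y)\gamma(x,y)$. We write
\[
w_1(x)=\int U(k)e^{ik\cdot x}dk,\qquad w_2(x)=\int W(k)e^{ik\cdot x}dk .
\]
The physical case is $U=W$, and $W=0$ gives the Hartree equation. The homogeneous state $\gamma_f=f(-i\nabla)$ is a steady solution when the background density $\rho_b$ equals $\rho_{\gamma_f}$. We assume throughout:
\begin{enumerate}
\item[(\textbf{H1})] $U,W\in C^1(\R^3\setminus\{0\})$ are radial and nonnegative, $W$ is nonincreasing in $|k|$, and $U+W\lesssim|k|^{-2}$, $|\nabla U|+|\nabla W|\lesssim|k|^{-3}$.
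\item[(\textbf{H2})] $f$ is radial and nonincreasing, $0\le f\le1$, and $f$ decays faster than any power of $|k|$.
\end{enumerate}
Nothing is assumed small, and $f$ may be discontinuous. The main example is the Coulomb Fermi sea
\begin{equation}\label{sea}
f=\mathbf 1_{\{|k|\le1\}},\qquad W(k)=\frac{\alpha}{2\pi^2|k|^2},\qquad\alpha>0 .
\end{equation}
With $U=W$, this is the electron gas with Fermi momentum $k_F=1/\alpha$ in atomic units, after rescaling space by $k_F$ and time by $k_F^2$.

The study of \eqref{sea} goes back to Overhauser \cite{O}, who found in 1962 that spin density waves lower its energy at every density. Delyon, Bernu, Baguet and Holzmann \cite{DBBH} estimated the gain at high density, and Gontier, Hainzl and Lewin \cite{GHL} proved that it is exponentially small. These are static results. Thouless \cite{T} showed that a positive energy Hessian makes all frequencies of the linearized dynamics real, but the converse fails in general. For instance, $i\dot z=az+b\bar z$ is stable when $a<-|b|$, although its energy is negative definite; see \cite{N}. Imaginary frequencies have been observed numerically in a screened version of the linearized equation at low density \cite{MK}.

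The rigorous study of the dynamics near $\gamma_f$ began with the work of Lewin and Sabin \cite{LS1,LS2} on the Hartree equation. For that equation, asymptotic stability of the Fermi sea with weak short-range forces was proved by Hadama \cite{H}, and the linearized Coulomb problem was studied in \cite{NY1,BGLN}. In these works the density solves a closed scalar equation, which leads to a Penrose criterion. The exchange term destroys this closure, and the known results treat it as a perturbation. Collot, Danesi, de Suzzoni and Mal\'ez\'e \cite{CDSM} proved scattering in dimensions $d\ge4$ under a smallness condition. Nguyen and You \cite{NY2} proved nonlinear Landau damping for $d\ge3$ when $U$ is bounded and $W$ is smooth and small. Dan \cite{D} proved that the plasmon poles persist under a small multiple of the Coulomb exchange. Spectral stability and all nonlinear questions are left open there.

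This leaves the following problems. 1) Which homogeneous states are linearly stable when the exchange term is not small? 2) Is the Overhauser instability a dynamical one? 3) Does linear instability persist in the nonlinear equation, for localized data and Coulomb forces? We solve them under (\textbf{H1})--(\textbf{H2}).

We first fix the setting. If $Q$ has the kernel $\hat Q(p,p')$ in momentum variables, its \emph{symbol} is the $n\times n$ matrix $g(k,q)=\hat Q(k+\frac q2,k-\frac q2)$. With convolutions taken in $k$, put
\[
\varrho=\int\tr g\,dk,\qquad j=\int(k\cdot q)\tr g\,dk,\qquad \cT g=U(q)\varrho\,I-W*g .
\]
Then $\cT g$ is the symbol of $\Phi_Q=w_1*\rho_Q-X_Q$. The mean-field Hamiltonian of $\gamma_f$ is $h=e(-i\nabla)$, where $e(k)=\frac12|k|^2-W*f$. For $Q=\gamma-\gamma_f$, equation \eqref{HF} becomes
\begin{equation}\label{pert}
i\partial_tg=E_qg+D_q\cT g+\cN(g),
\end{equation}
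where $\cN(g)$ is the symbol of $[\Phi_Q,Q]$ and
\[
D_q(k)=f(k-\tfrac q2)-f(k+\tfrac q2),\qquad E_q(k)=e(k+\tfrac q2)-e(k-\tfrac q2).
\]
Both $D_q$ and $E_q$ have the sign of $k\cdot q$; see \eqref{ward}. With the weight $\mu=\la k+\frac q2\ra^3\la k-\frac q2\ra^3$, we use the norms
\[
\|g\|_{Y_q}=\|\mu g\|_{L^4_k},\qquad \|g\|_{Z_q}=\|g\|_{Y_q}+\frac{|\varrho|+|j|}{|q|^2},\qquad \|g\|_Z=\int\|g(\cdot,q)\|_{Z_q}dq .
\]

The linear part of \eqref{pert} splits over $q$, and into multiples of the identity and traceless matrices. This gives the scalar equations
\begin{equation}\label{lin}
i\partial_tg=E_qg+D_q\cT_\nu g,\qquad \cT_\nu g=\nu U(q)\int g\,dk-W*g .
\end{equation}
Here $\nu=n$ is the charge channel, and $\nu=0$ is the spin channel, which is present only if $n\ge2$. A \emph{growing mode} is a solution $e^{\lambda t}g(k)$ of \eqref{lin} with $q\ne0$, $\operatorname{Re}\lambda>0$ and $0\ne g\in Y_q$. The Hessian of the energy on the unitary orbit of $\gamma_f$ is represented by the self-adjoint operators
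\[
L_{q,\nu}=|E_q|+|D_q|^{1/2}\,\cT_\nu\,|D_q|^{1/2}\qquad\text{on }L^2(\R^3).
\]
We write $n^-(L)$ for the supremum of the dimensions of the subspaces on which $\la L\cdot,\cdot\ra$ is negative definite.

\begin{theorem}[Instability index and sharp criterion]\label{Tlin}
Assume (\textbf{H1})--(\textbf{H2}).

i) For each $q\ne0$ and each channel $\nu$, all growing modes have real rates $\lambda$. The rates have finite multiplicity and can accumulate only at $0$. The number of linearly independent growing modes is $n^-(L_{q,\nu})\in\{0,1,\dots,\infty\}$.

ii) Let $\Lambda$ be the supremum of all these rates, with $\Lambda=0$ if there are none. Then $\Lambda<\infty$, and the linear part of \eqref{pert} generates a $C^0$ semigroup $S(t)$ on $Z$ with
\begin{equation}\label{semi}
\|S(t)\|_{Z\to Z}\le C_\sigma e^{\sigma t}\qquad\text{for all }\sigma>\Lambda,\ t\ge0 .
\end{equation}
\end{theorem}

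We call $\gamma_f$ \emph{linearly stable} if $\Lambda=0$. By Theorem \ref{Tlin}, this holds if and only if every $L_{q,\nu}$ is nonnegative. So the converse of Thouless's theorem is true for these states. For particles with spin, the criterion takes a form of Stoner type. Let $\beta\in[0,\infty]$ be the best constant such that
\begin{equation}\label{beta}
\iint W(k-k')|g(k)||g(k')|\,dk\,dk'\le\beta\int\frac{E_q}{D_q}|g|^2dk
\end{equation}
for all $q\ne0$ and all $g$ that vanish where $D_q=0$.

\begin{corollary}\label{Cor}
i) If $n\ge2$, then $\gamma_f$ is linearly stable if and only if $\beta\le1$.

ii) Replace $W$ by $\eta W$, $\eta\ge0$. There is $\eta_*\in[0,\infty]$ such that $\gamma_f$ is linearly stable if and only if $\eta\le\eta_*$. If $f=\tilde f(|k|^2)$ with $\tilde f$ Lipschitz and $\tilde f'$ rapidly decreasing, then $\eta_*>0$. If $n\ge2$ and neither $f$ nor $W$ vanishes almost everywhere, then $\eta_*<\infty$.
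\end{corollary}

In particular, there are no growing modes in the small-exchange setting of \cite{D} when the profile is nonincreasing. The Fermi sea behaves differently.

\begin{theorem}[The Coulomb Fermi sea]\label{Tsea}
Let $f,W$ be as in \eqref{sea}, with any $\alpha>0$, any $n\ge1$ and any $U$ as in (\textbf{H1}).

i) For $|q|=2$, each channel has infinitely many linearly independent growing modes.

ii) Every distribution that satisfies (\textbf{H2}) and is close enough to $f$ in $L^1$ is linearly unstable. This includes Fermi--Dirac distributions at low temperature.

iii) If $U=W$ and $\alpha$ is small, then $e^{-C/\sqrt\alpha}\le\Lambda\le e^{-c/\sqrt\alpha}$ with constants $C,c>0$.
\end{theorem}

Without exchange, $L_{q,\nu}\ge0$ and every state in (\textbf{H2}) is linearly stable. Theorem \ref{Tsea} says that $\eta_*=0$ for the Coulomb Fermi sea. Thus the Hartree equation is a singular limit as far as stability is concerned.

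For the nonlinear problem we take data $\gamma(0)=e^{iA}\gamma_fe^{-iA}$, where $A$ is self-adjoint with a Schwartz kernel. We measure their size by
\[
|A|_m=\max_{|\kappa|\le m}\ \sup_{p,p'}\ (1+|p|+|p'|)^m|\partial^\kappa\hat A(p,p')| .
\]
For large $m$ this controls the trace norm of $\gamma(0)-\gamma_f$. Solutions are the unique mild solutions in $Z$ constructed in Section \ref{Sloc}.

A state is a \emph{Gibbs state} at temperature $T>0$ if $f=(1+e^{(e(k)-e_F)/T})^{-1}$ for some $e_F\in\R$; see \cite{GL}. We denote by $\cH(\gamma,\gamma_f)$ the relative Fermi--Dirac entropy of \cite{LS3}, and by $\|\cdot\|$ the operator norm.

\begin{theorem}[Nonlinear stability]\label{Tstab}
i) Suppose $\Lambda=0$, and let $C_0>0$. If $\delta$ is small and $|A|_7\le\delta$, then the solution exists and satisfies $\|\gamma(t)-\gamma_f\|\le\delta^{1/2}$ for $0\le t\le C_0|\log\delta|$.

ii) Suppose $\gamma_f$ is a Gibbs state with $\beta<1$. There are $c,d>0$ such that
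\begin{equation}\label{coer}
T\cH(\gamma,\gamma_f)-\tfrac12\Tr(QX_Q)\ge c\Tr\big((1-\Delta)Q^2\big),\qquad Q=\gamma-\gamma_f,
\end{equation}
whenever $0\le\gamma\le1$, $\cH(\gamma,\gamma_f)<\infty$ and $\|Q\|\le d$.
\end{theorem}

The relative free energy $\mathcal F$ is the left side of \eqref{coer} plus $\frac12\int U|\varrho|^2dq\ge0$. Hence $\gamma_f$ is a strict local minimizer in case ii). If moreover $\|Q(0)\|<d$ and $\mathcal F(0)<cd^2$, then a norm-continuous solution with $\mathcal F(t)\le\mathcal F(0)$ obeys $\Tr((1-\Delta)Q^2)\le\mathcal F(0)/c$ for all time. This last consequence is conditional, since we prove neither global existence nor the free energy inequality. All the numbered statements are unconditional.

\begin{theorem}[Nonlinear instability]\label{Tinst}
Suppose $\Lambda>0$. For every $m$ there are $\epsilon_0,C>0$ with the following property. For every small $\delta>0$ there is $A$ with $|A|_m\le\delta$ such that the solution exists up to a time $t_\delta\le C|\log\delta|$ and
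\[
\|\gamma(t_\delta)-\Gamma\|\ge\epsilon_0
\]
for every bounded translation-invariant operator $\Gamma$.
\end{theorem}

Together, Theorems \ref{Tsea} and \ref{Tinst} show that at every density, Slater states arbitrarily close to the Coulomb Fermi sea lose translation invariance in logarithmic time.

We now describe the proofs. Splitting into even and odd parts puts \eqref{lin} in the separable Hamiltonian form studied by Lin and Zeng \cite{LZ}. The further reduction to a self-adjoint problem is standard in the random phase approximation \emph{provided} one of the two blocks is positive; see for example \cite{MK}. The theorem of \cite{LZ} needs a spectral gap and a finite index, and both can fail here, so we argue directly. There are three main points.

$\bullet$ The odd block is positive for every strength of the exchange. It has an exact ground state representation, which comes from the monotonicity of $W$ and the identity $E_q=k\cdot q+W*D_q$. This Ward-type identity is also used in \cite{D}.

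$\bullet$ The Coulomb field is singular at $q=0$. The space $Z$ is designed so that conservation of charge and momentum cancels this singularity, in both the linear and the quadratic terms.

$\bullet$ Growing modes are not localized in space. We use wave packets and a bootstrap in the tradition of Guo--Strauss \cite{GS} and Grenier \cite{G}. The norm of $Z$ does not grow as a packet widens, so no higher-order expansion is needed.

Section \ref{Slin} contains the linear theory. Sections \ref{Sstab} and \ref{Sinst} treat nonlinear stability and instability, and Section \ref{Ssea} treats the Fermi sea. The quadratic estimate is proved in the Appendix.

\noindent\textbf{Notation.} We write $\la k\ra=(1+|k|^2)^{1/2}$ and $\|\cdot\|_r=\|\cdot\|_{L^r_k}$. The symbol $\tr$ is the trace in $\mathbb C^n$, and $\Tr$ is the operator trace. The symbol of $Q^*$ is $g^\dagger(k,q)=g(k,-q)^*$.

\section{Linear stability/instability of homogeneous states}\label{Slin}

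\subsection{Preliminary estimates}
The H\"older and Hardy--Littlewood--Sobolev inequalities give, for $W$ and equally for $|k|^{-2}$,
\begin{equation}\label{conv}
\|W*g\|_\infty\lesssim\|g\|_1+\|g\|_4,\qquad\|W*g\|_6\lesssim\|g\|_2,\qquad\|W*g\|_3\lesssim\|g\|_{3/2}.
\end{equation}
The larger of $\la k\pm\frac q2\ra$ is $\gtrsim\la k\ra+\la q\ra$. Therefore
\begin{equation}\label{emb}
\la q\ra^3(\|g\|_1+\|g\|_4)+\|\la k\ra^2g\|_1\lesssim\|g\|_{Y_q},\qquad\la q\ra^3\|\cT g\|_\infty\lesssim\|g\|_{Z_q}.
\end{equation}
By (\textbf{H2}), $f$ is a superposition of indicator functions of balls, with respect to a measure whose moments are all finite. Hence
\begin{equation}\label{Dest}
\|\mu D_q\|_r\lesssim\la q\ra^3\quad(1\le r\le\infty),\qquad\|D_q-D_{q'}\|_{Y_q}\lesssim|q-q'|^{1/4},
\end{equation}
where the second bound holds for $q,q'$ in any bounded set, including $q'=0$.

Put $F_W(l)=lW(l)$ and $F_U(l)=lU(l)$. Treating $|l-l'|\le|l|/2$ and its complement separately, we obtain
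\begin{equation}\label{Flip}
|F_W(l)-F_W(l')|+|F_U(l)-F_U(l')|\lesssim|l-l'|\big(|l|^{-2}+|l'|^{-2}\big).
\end{equation}
In the same way, $|W(l)-W(l')|\lesssim|l-l'|^{1/2}(|l|^{-5/2}+|l'|^{-5/2})$. So $W*g$ is uniformly $C^{1/2}$ when $g\in L^1\cap L^\infty$.

For fixed $q\ne0$, the operator $D_q\cT$ is bounded on $Y_q$, and $e^{-itE_q}$ is a $C^0$ group of isometries. The linearized equation therefore generates a $C^0$ group $S_q(t)$ on $Y_q$.

\subsection{The separable Hamiltonian structure}
Fix $q\ne0$ and $\nu$, and drop them from the notation. Let $\Omega=\{k\cdot q>0\}$ and $J=\operatorname{sgn}(k\cdot q)$, and let $k^*$ be the reflection of $k$ in $\partial\Omega$. By (\textbf{H2}), $D\ge0$ on $\Omega$ and $D(k^*)=-D(k)$. By (\textbf{H1}),
\[
G(k,k'):=W(k-k')-W(k-k'^*)\ge0\qquad\text{for }k,k'\in\Omega .
\]
It follows that on $\Omega$,
\begin{equation}\label{ward}
E=k\cdot q+W*D=k\cdot q+\int_\Omega G(k,k')D(k')\,dk'\ge k\cdot q .
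\end{equation}
Thus $D=J|D|$ and $E=J|E|$. The substitution $g=|D|^{1/2}u$ leads from \eqref{lin} to
\begin{equation}\label{JL}
i\partial_tu=JLu,\qquad L=|E|+K,\qquad K=|D|^{1/2}\cT_\nu|D|^{1/2}.
\end{equation}
For every $s\ge0$, the operator $\la k\ra^sK\la k\ra^s$ is compact on $L^2$, with norm locally bounded in $q\ne0$. To see this, split $W$ into a part with small $L^1$ norm and a part in $L^2$; the latter gives a Hilbert--Schmidt operator. In particular, $L$ and $e^{-itJL}$ preserve the space
\[
\mathcal D=\{u:\ \la k\ra^su\in L^2\text{ for all }s\}.
\]

The reflection commutes with $L$ and anticommutes with $J$. Identify even and odd functions with their restrictions to $\Omega$, and let $L_+$ and $L_-$ be the corresponding parts of $L$. They are self-adjoint on the domain of $E$. In terms of the even and odd parts $u_\pm$ of $u$, equation \eqref{JL} reads
\begin{equation}\label{sep}
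i\partial_tu_+=L_-u_-,\qquad i\partial_tu_-=L_+u_+ .
\end{equation}

\begin{lemma}\label{Lpos}
On $L^2(\Omega)$ we have $L_-\ge k\cdot q$. In particular $L_-$ is injective and $n^-(L)=n^-(L_+)$.
\end{lemma}

\begin{proof}
The direct term vanishes on odd functions. Hence $L_-$ is $E$ minus the integral operator with kernel $D(k)^{1/2}G(k,k')D(k')^{1/2}$. By \eqref{ward} and the symmetry of $G$,
\[
\la L_-u,u\ra=\int_\Omega(k\cdot q)|u|^2+\frac12\iint_{\Omega\times\Omega}G(k,k')\big|D(k')^{1/2}u(k)-D(k)^{1/2}u(k')\big|^2 .\qedhere
\]
\end{proof}

\subsection{Counting the growing modes}
Let $B=L_+-L_-$. Since $\la k\ra B\la k\ra$ is compact and $L_-^{1/2}\la k\ra^{-1}$ is bounded, $L_-^{1/2}BL_-^{1/2}$ extends to a compact self-adjoint operator $K_0$. Therefore
\[
M:=L_-^2+K_0=L_-^{1/2}L_+L_-^{1/2}
\]
is self-adjoint on the domain of $L_-^2$, and its essential spectrum lies in $[0,\infty)$.

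\begin{proof}[Proof of Theorem \ref{Tlin} i)]
A growing mode satisfies
\begin{equation}\label{mode}
g=Db,\qquad b=(i\lambda-E)^{-1}\cT_\nu g\in L^\infty .
\end{equation}
So $u=J|D|^{1/2}b\in\mathcal D$ solves $JLu=i\lambda u$, and $g=|D|^{1/2}u$. Conversely, an $L^2$ solution of $JLu=i\lambda u$ vanishes where $D=0$. For it, $g=|D|^{1/2}u$ satisfies $g=D(i\lambda-E)^{-1}\cT_\nu g$ with $\cT_\nu g\in L^6+L^\infty$, so $g$ is a growing mode. It is thus enough to study
\[
i\lambda u_+=L_-u_-,\qquad i\lambda u_-=L_+u_+ .
\]
For a nonzero solution, $z=L_-^{1/2}u_-$ is nonzero and $Mz=-\lambda^2z$. Hence $\lambda^2$ is real, and so $\lambda>0$. Conversely, if $Mz=-\lambda^2z$ with $\lambda>0$, then $u_+=L_-^{1/2}z$ and $u_-=(i\lambda)^{-1}L_+u_+$ give a solution. Both maps are injective. The growing modes therefore correspond, with multiplicity, to the negative eigenvalues of $M$.

It remains to show $n^-(M)=n^-(L_+)$. We have $\la Mz,z\ra=\la L_+u,u\ra$ with $u=L_-^{1/2}z$, and $L_-^{1/2}$ is injective. This gives $n^-(M)\le n^-(L_+)$. For the reverse inequality, take a finite-dimensional negative subspace of $L_+$ and apply the spectral projection $\mathbf 1_{[1/s,s]}(L_-)$. These projections converge to the identity in the graph norm as $s\to\infty$, because $L_-$ is injective. For large $s$ the image is a negative subspace of the same dimension, and it lies in $L_-^{1/2}(\operatorname{dom}M)$.
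\end{proof}

Let $\lambda_q\ge0$ be the largest rate at $(q,\nu)$, or $0$ if there is none, so that $M\ge-\lambda_q^2$. Lemma \ref{Lpos} gives $\|L_-^{-1/2}u\|_2^2\le\int_\Omega|u|^2/(k\cdot q)$. Testing $M$ on $L_-^{-1/2}u$, we get
\begin{equation}\label{var}
\la L_+u,u\ra\ge-\lambda_q^2\int_\Omega\frac{|u|^2}{k\cdot q}\,dk
\end{equation}
for $u$ in the domain of $E$ for which the integral is finite.

\subsection{Semigroup estimates}

\begin{proof}[Proof of Theorem \ref{Tlin} ii)]
We prove $\|S_q(t)\|_{Z_q\to Z_q}\le C_\sigma e^{\sigma t}$ uniformly in $q$. Integration in $q$ then gives \eqref{semi}, and dominated convergence gives strong continuity. In Steps 1 and 2, $\sigma>0$ is arbitrary.

\emph{Step 1: small $q$.} Take the first two moments of the linearized equation, which is allowed by \eqref{emb}. Using $E=k\cdot q+W*D$, $\int D=0$ and $\int(k\cdot q)D=|q|^2\int f$, we find
\begin{align*}
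i\partial_t\varrho&=j,\\
i\partial_tj&=\omega_q^2\varrho+\int\big((k\cdot q)^2+q\cdot(F_W*D)\big)\tr g\,dk,\qquad\omega_q^2=n|q|^2U(q)\int f .
\end{align*}
Here $0\le\omega_q^2\lesssim1$, and $|F_W*D|\lesssim|q|$ by \eqref{Flip}. Set $x(t)=|q|^{-2}(|\varrho|+|j|)$ and $y(t)=\|g\|_{Y_q}$. The oscillator above has a propagator of size $O(1+t)$, uniformly in $q$. By \eqref{emb} and \eqref{Dest}, for $|q|\le1$,
\begin{align*}
x(t)&\lesssim(1+t)x(0)+\int_0^t(1+t-s)y(s)\,ds,\\
y(t)&\le y(0)+C|q|^{1/4}\int_0^t(x+y)\,ds .
\end{align*}
Multiply by $e^{-\sigma t}$ and take suprema over a finite time interval. If $|q|\le q_1(\sigma)$, the last term can be absorbed. Hence $x+y\le C_\sigma e^{\sigma t}(x(0)+y(0))$.

\emph{Step 2: equation \eqref{JL} for large $q$.} Let $\Pi_\pm$ be the multiplications by $\mathbf 1_{\pm\Omega}$. The block-diagonal part of $JL$ is self-adjoint, so
\[
\|e^{-itJL}\|\le\exp\big(t\|\Pi_+K\Pi_-\|\big).
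\]
For $k\in\Omega$ and $k'\in-\Omega$, put $p=k-\frac q2$ and $p'=k'+\frac q2$. Then $|D(k)|\le f(p)$ and $|D(k')|\le f(p')$. Also, either $|k-k'|\ge|q|/2$ or $|q|\lesssim\la p\ra\la p'\ra$. For $|q|\ge1$, the kernel of $\Pi_+K\Pi_-$ is therefore bounded by
\[
C|q|^{-1}\la p\ra f(p)^{1/2}\big(1+|k-k'|^{-2}\big)\la p'\ra f(p')^{1/2}.
\]
This gives $\|\Pi_+K\Pi_-\|\lesssim|q|^{-1}$. Hence $\|e^{-itJL}\|\le e^{\sigma t}$ for $|q|\ge q_2(\sigma)$.

Steps 1 and 2 bound the rates by $\sigma$ outside $q_1\le|q|\le q_2$. Inside this range, $\lambda_q^2\le\|K_0\|$ is bounded. So $\Lambda<\infty$, and from now on we take $\sigma>\Lambda$.

\emph{Step 3: equation \eqref{JL} for $q_1\le|q|\le q_2$.} Let $u(0)\in\mathcal D$. By \eqref{sep}, $z=L_-^{1/2}u_-$ solves $\partial_t^2z=-Mz$ with $\partial_tz(0)=-iL_-^{1/2}L_+u_+(0)$. The spectral theorem gives
\[
\|z(t)\|_2\lesssim(1+t)e^{\Lambda t}\|\la k\ra^2u(0)\|_2 .
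\]
Next, $i\partial_t(Bu_+)=BL_-^{1/2}z$, and $BL_-^{1/2}$ is bounded. Finally, \eqref{sep} is a unitary evolution with source $(0,Bu_+)$, since $L_+=L_-+B$. Two integrations in time yield
\[
\|u(t)\|_2\lesssim(1+t)^3e^{\Lambda t}\|\la k\ra^2u(0)\|_2,
\]
uniformly in this range of $q$.

\emph{Step 4: return to $g$.} For $|q|\ge q_1$, the norms of $Z_q$ and $Y_q$ are uniformly equivalent, and we may treat each channel separately. Duhamel's formula
\begin{equation}\label{duh}
g(t)=e^{-itE}g_0-i\int_0^te^{-i(t-s)E}D\cT_\nu g(s)\,ds
\end{equation}
shows that $g=e^{-itE}g_0+|D|^{1/2}u$, where
\[
i\partial_tu=JLu+J|D|^{1/2}\cT_\nu e^{-itE}g_0,\qquad u(0)=0 .
\]
By \eqref{emb}, the source is bounded pointwise by $C|D|^{1/2}\la q\ra^{-3}\|g_0\|_{Y_q}$. Steps 2 and 3 then give $\|u(t)\|_2\lesssim e^{\sigma t}\la q\ra^{-3}\|g_0\|_{Y_q}$. By \eqref{conv}, $\cT_\nu g(t)$ obeys the same bound in $L^6+L^\infty$. Insert this in \eqref{duh} and use \eqref{Dest} with $r=4$ and $r=12$. We obtain $\|g(t)\|_{Y_q}\lesssim e^{\sigma t}\|g_0\|_{Y_q}$.
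\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
i) Since $L_{q,n}\ge L_{q,0}$, stability is equivalent to $L_{q,0}\ge0$ for all $q\neq0$. Put $g=|D|^{1/2}u$ and use $W\ge0$ together with monotone convergence. The condition becomes \eqref{beta} with constant $1$.

ii) By \eqref{ward}, $|E|=|k\cdot q|+\eta|W*D|$. So $L$ is affine in $\eta$, and it is nonnegative at $\eta=0$. The stable values of $\eta$ thus form a closed interval containing $0$.

Under the assumption on $\tilde f$, the function $\chi=D/(k\cdot q)$ is bounded in $L^1\cap L^\infty$, uniformly in $q$. The Schur test gives
\[
\iint W(k-k')|g(k)||g(k')|\le\|W*\chi\|_\infty\int\frac{|g|^2}{\chi} .
\]
Hence $L\ge0$ for small $\eta$.

For the last claim, take $\nu=0$ and $u=|D|^{1/2}$. Then
\[
\la Lu,u\ra=\int(k\cdot q)D-4\eta\iint_{\Omega\times\Omega}W(k-k'^*)D(k)D(k').
\]
Choose a radius $r_0>0$ near which $f$ is not constant, and take $0<|q|<2r_0$. Then $D>0$ on the open set $\{|k-\frac q2|<r_0<|k+\frac q2|\}$, whose closure meets $\partial\Omega$. Since $W>0$ near the origin, the double integral is positive. So $\la Lu,u\ra<0$ for large $\eta$.
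\end{proof}

\section{Nonlinear stability}\label{Sstab}

\subsection{Local solutions}\label{Sloc}
For an operator $\Phi$ with symbol $a$, put
\[
\|\Phi\|_{\mathcal M}=\int\la q\ra^3\|a(\cdot,q)\|_\infty dq .
\]
Then $\|\Phi\|\le\|\Phi\|_{\mathcal M}$, and $\|\Phi_Q\|_{\mathcal M}\lesssim\|g\|_Z$ by \eqref{emb}. Compose the kernels and use $\la p\ra\lesssim\la p-p''\ra\la p''\ra$. This shows that the symbol $\tilde g$ of $\Phi Q$, or of $Q\Phi$, satisfies
\begin{equation}\label{prod}
\|\tilde g(\cdot,q)\|_{Y_q}\lesssim\int\la q'\ra^3\|a(\cdot,q')\|_\infty\|g(\cdot,q-q')\|_{Y_{q-q'}}dq' .
\end{equation}
Since $|q|^{-2}$ is locally integrable, \eqref{emb} also gives
\begin{equation}\label{crude}
\|g\|_Z\lesssim\int\|g(\cdot,q)\|_{Y_q}dq+\sup_q\|g(\cdot,q)\|_{Y_q}.
\end{equation}

\begin{lemma}\label{Lquad}
For all $g\in Z$, $\|\cN(g)\|_Z\lesssim\|g\|_Z^2$.
\end{lemma}

The proof is in the Appendix. By polarization, $\cN$ is locally Lipschitz on $Z$. So the equation
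\begin{equation}\label{mild}
g(t)=S(t)g(0)-i\int_0^tS(t-s)\cN(g(s))\,ds
\end{equation}
has a unique maximal solution in $C_tZ$, which continues as long as its norm stays bounded. Uniqueness shows that $g=g^\dagger$ is preserved. Thus $\Phi_{Q(t)}$ is bounded, self-adjoint and norm-continuous in $t$.

With $\Phi_Q$ given, the equation $i\partial_tQ=[h,Q]+[\Phi_Q,\gamma_f+Q]$ is linear. If $Q(0)$ is bounded, its Dyson series converges in operator norm, and by \eqref{prod} also in $L^1_q(Y_q)$. Therefore
\[
\gamma(t)=\mathcal U(t)\gamma(0)\mathcal U(t)^*,
\]
where $\mathcal U$ is the unitary propagator of $h+\Phi_Q$. In particular $0\le\gamma(t)\le1$, and projections remain projections.

Our initial data are given by the series
\begin{equation}\label{data}
Q(0)=\sum_{s\ge1}\frac{1}{s!}(i\operatorname{ad}_A)^s\gamma_f .
\end{equation}
The symbol of its first term is $iD_q$ times the symbol of $A$. By \eqref{prod}, $\operatorname{ad}_A$ has norm $O(\|A\|_{\mathcal M})$ on both $L^1_q(Y_q)$ and $L^\infty_q(Y_q)$.

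\subsection{Stability on logarithmic time scales}
\begin{proof}[Proof of Theorem \ref{Tstab} i)]
If $|A|_7\le\delta$, then \eqref{Dest}, \eqref{crude} and \eqref{data} give $\|g(0)\|_Z\lesssim\delta$. Apply \eqref{semi} with $\sigma=1/(4C_0)$. A continuity argument in \eqref{mild} gives
\[
\|g(t)\|_Z\lesssim\delta e^{\sigma t}\le\delta^{3/4}\qquad\text{for }t\le C_0|\log\delta| .
\]
Then $\|Q(t)\|\le\|Q(0)\|+2\int_0^t\|\Phi_Q\|\,ds\le\delta^{1/2}$ for small $\delta$.
\end{proof}

\subsection{Coercivity of the free energy}
For matrices, $\cH(\gamma,\gamma')=\Tr\big(\phi(\gamma)-\phi(\gamma')-\phi'(\gamma')(\gamma-\gamma')\big)$, where $\phi(x)=x\log x+(1-x)\log(1-x)$. We use two results of Lewin and Sabin \cite[Theorems 2 and 3]{LS3}. First, in infinite dimensions $\cH$ is the limit of its values on the compressions by any increasing sequence of finite-rank projections that tends strongly to the identity. Second,
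\[
\cH(\gamma,\gamma')\ge c\Tr\big((1+|\phi'(\gamma')|)(\gamma-\gamma')^2\big).
\]
An inequality of this type was used in \cite{GHL} to bound the critical temperature. To reach the sharp threshold, we combine it with the exact second variation.

\begin{proof}[Proof of Theorem \ref{Tstab} ii)]
Since $\phi'(\gamma_f)=(e_F-h)/T$, the second result gives
\begin{equation}\label{klein}
T\cH\ge c_1\|g\|_*^2,\qquad\|g\|_*^2:=\iint(1+|k|^2+|q|^2)|g|^2dk\,dq .
\end{equation}
For matrices, Taylor's formula with $\gamma_s=\gamma'+sQ$ and $Q=\gamma-\gamma'$ reads
\[
\cH(\gamma,\gamma')=\int_0^1(1-s)\int_0^\infty\Big(\Tr\big[(Q(\gamma_s+\tau)^{-1})^2\big]+\Tr\big[(Q(1-\gamma_s+\tau)^{-1})^2\big]\Big)d\tau\,ds .
\]
The map $R\mapsto\Tr(QRQR)$ is monotone on positive matrices. If $\|Q\|\le d$, we therefore get a lower bound by replacing $\gamma_s$ with $\gamma'+d$, and $1-\gamma_s$ with $1-\gamma'+d$. Apply this to compressions of $\gamma$ and $\gamma_f$. The compressions of $Q$ converge in Hilbert--Schmidt norm, and the resolvents converge strongly. Fatou's lemma gives
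\begin{equation}\label{hess}
\cH\ge\frac12\iint m_d\,|g|^2dk\,dq ,
\end{equation}
where, with $f_\pm=f(k\pm\frac q2)$,
\[
m_d=\int_0^\infty\Big(\frac1{(f_++d+\tau)(f_-+d+\tau)}+\frac1{(1-f_++d+\tau)(1-f_-+d+\tau)}\Big)d\tau .
\]
The function $f$ is continuous with values in $(0,1)$. Hence $m_d/m_0\to1$ locally uniformly as $d\to0$. Integration gives $Tm_0=E_q/D_q$.

Now split $g=g_1+g_2$ according to $|k|+|q|\le R$ or $|k|+|q|>R$. By H\"older's inequality,
\[
\int\|g(\cdot,q)\|_{3/2}^2dq\lesssim\|g\|_*^2,\qquad\int\|g_2(\cdot,q)\|_{3/2}^2dq\lesssim R^{-1}\|g\|_*^2 .
\]
Using \eqref{beta} for $g_1$ and \eqref{conv} for the other terms, we find
\[
\Tr(QX_Q)\le\beta T\iint m_0|g_1|^2dk\,dq+CR^{-1/2}\|g\|_*^2 .
\]
Let $\theta=(1-\beta)/2$. Choose $R$ with $CR^{-1/2}\le\theta c_1$. Then choose $d$ with $(1-\theta)m_d\ge\beta m_0$ on $\{|k|+|q|\le R\}$. Apply \eqref{klein} to $\theta T\cH$ and \eqref{hess} to $(1-\theta)T\cH$. The left side of \eqref{coer} is then at least $\frac12\theta c_1\|g\|_*^2$, and $\|g\|_*^2$ is comparable to $\Tr((1-\Delta)Q^2)$.
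\end{proof}

\section{Nonlinear instability}\label{Sinst}

\subsection{A growing wave packet}
Fix $m$ and put $N=2m+3$. Choose a growing mode, with wave vector $q_0$ and rate $\lambda$, and a number $\sigma$ such that
\begin{equation}\label{gap}
\lambda\le\Lambda<\sigma<\Big(1+\frac1{8N}\Big)\lambda .
\end{equation}
Multiply the mode by $I$ or by a nonzero traceless matrix, according to its channel. This gives a matrix-valued mode $g_*=D_{q_0}b$, with $b$ as in \eqref{mode}. Since $g_*\in L^1\cap L^\infty$, the function $b$ is bounded and uniformly $C^{1/2}$.

Take $0\le\chi\in C_c^\infty(\{|k|<1\})$ with $\chi(0)=\int\chi=1$. For small $r>0$ put
\[
\chi_r=r^{-3}\chi(\cdot/r),\qquad b_r(k)=\chi(rk)\,(b*\chi_r)(k).
\]
Then $|b_r|\lesssim1$ and $|b_r-b|\lesssim r^{1/2}\la k\ra$. For small $a>0$, let $A=A_0+A_0^*$, where $A_0$ has the symbol $-ia\chi_r(q-q_0)b_r(k)$. Clearly
\begin{equation}\label{Asize}
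|A|_m\lesssim ar^{-N},\qquad\|A\|_{\mathcal M}\lesssim a .
\end{equation}
Let $g(0)$ be the symbol of $e^{iA}\gamma_fe^{-iA}-\gamma_f$, and set
\[
g^{\rm app}(t)=ae^{\lambda t}(P+P^\dagger),\qquad P(k,q)=\chi_r(q-q_0)g_*(k).
\]

\begin{lemma}\label{Lpack}
For $t\ge0$, with constants independent of $a$ and $r$,
\[
\|g^{\rm app}(t)\|_Z\lesssim ae^{\lambda t},\qquad\|S(t)g(0)-g^{\rm app}(t)\|_Z\lesssim a\big(r^{1/4}+ar^{-3}\big)e^{\sigma t}.
\]
\end{lemma}

\begin{proof}
The first bound is immediate. The first term of \eqref{data} has the symbol $a\chi_r(q-q_0)D_qb_r$ plus its adjoint. Its norm is $O(a)$ in $L^1_q(Y_q)$ and $O(ar^{-3})$ in $L^\infty_q(Y_q)$. By \eqref{crude}, the sum of the remaining terms is $O(a^2r^{-3})$ in $Z$. For $|q-q_0|\le r$, \eqref{Dest} gives $\|D_qb_r-g_*\|_{Y_q}\lesssim r^{1/4}$. Hence
\[
\|g(0)-g^{\rm app}(0)\|_Z\lesssim ar^{1/4}+a^2r^{-3}.
\]
For the same $q$, we have $|E_q-E_{q_0}|\lesssim r^{1/2}\la k\ra$ and $|U(q)-U(q_0)|\lesssim r$. Together with \eqref{Dest} and the rapid decay of $g_*$, this gives
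\[
\|(E_q+D_q\cT-i\lambda)g_*\|_{Z_q}\lesssim r^{1/4}.
\]
Thus $g^{\rm app}$ solves the linearized equation with an error $O(ar^{1/4}e^{\lambda t})$ in $Z$. The lemma follows from \eqref{semi}, Duhamel's formula and $\sigma>\lambda$.
\end{proof}

\subsection{Proof of nonlinear instability}
Let $\theta>0$ be small and fixed, and let $t_*$ be large. Take
\[
a=\theta e^{-\lambda t_*},\qquad r=e^{-\lambda t_*/(2N)} .
\]
By \eqref{Asize}, $|A|_m\lesssim e^{-\lambda t_*/2}$. So $|A|_m\le\delta$ holds for some $t_*=t_\delta$ comparable to $|\log\delta|$. By \eqref{gap},
\[
\big(r^{1/4}+ar^{-3}\big)e^{(\sigma-\lambda)t_*}\to0\qquad\text{as }t_*\to\infty .
\]
Lemma \ref{Lpack} then gives, on $[0,t_*]$,
\[
\|S(t)g(0)-g^{\rm app}(t)\|_Z=o(1)\,ae^{\lambda t},\qquad\|S(t)g(0)\|_Z\le C_1ae^{\lambda t}.
\]

Suppose that $\|g(s)\|_Z\le2C_1ae^{\lambda s}$ for $s\le t\le t_*$. Since $\sigma<2\lambda$, Lemma \ref{Lquad} and \eqref{semi} bound the integral in \eqref{mild} by
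\[
C\int_0^te^{\sigma(t-s)}a^2e^{2\lambda s}ds\le C_2a^2e^{2\lambda t}\le C_2\theta\,ae^{\lambda t}.
\]
If $C_2\theta<C_1$, this improves the assumed bound. The solution therefore exists on $[0,t_*]$, and
\begin{equation}\label{final}
\|g(t_*)-\theta(P+P^\dagger)\|_Z\le C_2\theta^2+o(1).
\end{equation}

It remains to pass to the operator norm. Take a Lebesgue point $k_0$ of $g_*$ with $g_*(k_0)\ne0$. There are vectors $v_1,v_2\in\mathbb C^n$ and a real $\zeta\in C_c^\infty(\{|k|<|q_0|/4\})$ such that
\[
c_0:=\int\zeta(k-k_0)^2\la v_1,g_*(k)v_2\ra\,dk\ne0 .
\]
Define $\hat\varphi_1(p)=\zeta(p-k_0-\frac{q_0}2)v_1$ and $\hat\varphi_2(p)=\zeta(p-k_0+\frac{q_0}2)v_2$. These have disjoint supports, so $\la\varphi_1,\Gamma\varphi_2\ra=0$ for every bounded translation-invariant $\Gamma$, and in particular for $\gamma_f$.

By \eqref{emb}, the functional $Q\mapsto\la\varphi_1,Q\varphi_2\ra$ is bounded on $Z$. For small $r$ it vanishes on $P^\dagger$, and its value on $P$ tends to $c_0$ as $r\to0$. So \eqref{final} gives
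\[
|\la\varphi_1,(\gamma(t_*)-\Gamma)\varphi_2\ra|\ge|c_0|\theta-C\theta^2-o(1)\ge\tfrac12|c_0|\theta ,
\]
if $\theta$ is small and then $t_*$ is large. This proves Theorem \ref{Tinst}. \qed

\section{The Coulomb Fermi sea}\label{Ssea}

Let $f,W$ be as in \eqref{sea}. Direct integration gives the classical formula
\begin{equation}\label{self}
(W*f)(p)=\frac\alpha\pi\Big(1+\frac{1-|p|^2}{2|p|}\log\Big|\frac{1+|p|}{1-|p|}\Big|\Big).
\end{equation}
Our test functions concentrate where two Fermi spheres touch, following the mechanism found by Overhauser \cite{O}; see also \cite{DBBH}.

\begin{proof}[Proof of Theorem \ref{Tsea}]
By rotation invariance we may take $q=(0,0,2)$. Write $k=(k_\perp,s)$. For small $\ell>0$ let $N=\log(1/\ell)$ and
\[
u_\ell=s^{-1}\mathbf 1_{R_\ell},\qquad R_\ell=\{|k_\perp|\le\ell,\ \ell^2\le s\le\ell^{3/2}\}\subset\Omega .
\]
On $R_\ell$ we have $|k_\perp|^2\le s$. Hence $D=1$ and $\big||k\pm\frac q2|-1\big|\lesssim s$ there. By \eqref{self}, $E\lesssim s(1+\alpha N)$ on $R_\ell$. Therefore
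\[
\int Eu_\ell^2\lesssim(1+\alpha N)\ell^2N,\qquad\int u_\ell=\frac\pi2\ell^2N .
\]
For $|k_\perp|\le\ell/2$ and $0\le s,s'\le\ell^{3/2}$,
\[
\int_{|k_\perp'|\le\ell}\frac{dk_\perp'}{|k_\perp-k_\perp'|^2+(s-s')^2}\ge\pi\log\Big(1+\frac1{4\ell}\Big)\gtrsim N .
\]
So $\iint W(k-k')u_\ell(k)u_\ell(k')\gtrsim\alpha\ell^2N^3$. The reflected exchange term in $L_+$ is nonpositive on $u_\ell$, and we discard it. In either channel,
\begin{equation}\label{test}
\la L_+u_\ell,u_\ell\ra\le\ell^2N\Big(C\big(1+\alpha N+U(q)\ell^2N\big)-c\,\alpha N^2\Big),
\end{equation}
where $C,c>0$ depend only on $n$.

i) Put $v_\ell=\ell^{-1}N^{-3/2}u_\ell$. By \eqref{test}, $\la L_+v_\ell,v_\ell\ra\le-c\alpha/2$ for small $\ell$. Also $\|v_\ell\|_1\to0$ as $\ell\to0$. Fix $\ell$. For $\ell'$ small enough, $v_\ell$ and $v_{\ell'}$ have disjoint supports, and so
\[
|\la L_+v_\ell,v_{\ell'}\ra|\le\|(L_+-E)v_\ell\|_\infty\|v_{\ell'}\|_1\to0\qquad\text{as }\ell'\to0 .
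\]
Choosing $\ell_1\gg\ell_2\gg\cdots$ successively, we obtain negative subspaces of every finite dimension. Thus $n^-(L_+)=\infty$, and Theorem \ref{Tlin} i) applies.

ii) Fix $\ell$ such that the right side of \eqref{test} is negative. The function $u_\ell$ is bounded and has compact support. By \eqref{conv}, $\la L_+u_\ell,u_\ell\ra$ depends continuously on $f\in L^1$, as long as $0\le f\le1$. So it stays negative for nearby distributions.

iii) Let $U=W$ and $\alpha\le1$. Take $N=C_1\alpha^{-1/2}$ with $C_1$ large. Then \eqref{test} gives $\la L_+u_\ell,u_\ell\ra\le-\ell^2$, while $\int u_\ell^2/(k\cdot q)\le\ell^{-2}$. By \eqref{var},
\[
\Lambda\ge\ell^2=e^{-2C_1/\sqrt\alpha}.
\]

For the upper bound we use the estimate of Gontier, Hainzl and Lewin \cite[Section II]{GHL}: for small $\alpha$,
\[
|\Delta+1|-\frac\alpha{|x|}\ge-\epsilon_\alpha\quad\text{on }L^2(\R^3),\qquad\epsilon_\alpha=2e^{-\sqrt{\pi/\alpha}}.
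\]
Let $q\ne0$ be arbitrary. On $\{D\ne0\}$, exactly one of the points $k\pm\frac q2$ lies in the unit ball. Hence
\[
|E|\ge|k\cdot q|=\tfrac12\big||k+\tfrac q2|^2-1\big|+\tfrac12\big||k-\tfrac q2|^2-1\big|\qquad\text{on }\{D\ne0\}.
\]
Drop the direct term and average two translates of the quoted estimate in momentum variables. This gives $L\ge-\epsilon_\alpha$.

If $|q|\ge3$, then $|E|\ge3/2$ on $\{D\ne0\}$, and the exchange part of $K$ has norm $O(\alpha)$. So $L\ge0$ for small $\alpha$. If $|q|\le3$, let $Mz=-\lambda^2z$ with $\lambda>0$ and $\|z\|_2=1$. The function $z$ is supported in $\{D\ne0\}$, because $M=E^2$ on the complement. On $\{D\ne0\}$ the operator $L_-$ is bounded uniformly in $q$ and $\alpha$, since it contains no direct term. Therefore
\[
\lambda^2=-\la L_+L_-^{1/2}z,L_-^{1/2}z\ra\le\epsilon_\alpha\la L_-z,z\ra\lesssim\epsilon_\alpha .\qedhere
\]
\end{proof}

\section{Appendix: proof of Lemma \ref{Lquad}}

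By \eqref{emb} and \eqref{prod}, $\int\|\cN(g)\|_{Y_q}dq\lesssim\|g\|_Z^2$. It remains to estimate the two moments of $\cN(g)$. We compute $\int\phi(k)\tr(\cdot)\,dk$ for an affine function $\phi(k)=c+k\cdot v$. The bound just obtained also holds with absolute values inside the integrals. This justifies the changes of variables below for almost every $q$.

\emph{The direct term.} The symbol of $[w_1*\rho_Q,Q]$ is
\[
\int U(l)\varrho(l)\big(g(k-\tfrac l2,q-l)-g(k+\tfrac l2,q-l)\big)dl .
\]
Its moment is therefore
\[
\int v\cdot F_U(l)\,\varrho(l)\varrho(q-l)\,dl=\frac12\int v\cdot\big(F_U(l)-F_U(l-q)\big)\varrho(l)\varrho(q-l)\,dl .
\]
This vanishes for $v=0$. For $v=q$, \eqref{Flip} bounds it by
\begin{equation}\label{dirb}
C|q|^2\int\frac{|\varrho(l)|}{|l|^2}|\varrho(q-l)|\,dl\lesssim|q|^2\int\|g(\cdot,l)\|_{Z_l}\|g(\cdot,q-l)\|_{Z_{q-l}}dl .
\end{equation}

\emph{The exchange term.} We have $\hat X_Q(p,p')=\int W(l)\hat Q(p-l,p'-l)\,dl$. Let $p=k+\frac q2$ and $p'=k-\frac q2$. The moment of $QX_Q$ is
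\[
\iiint W(l)\phi(k)\tr\big(\hat Q(p,p'')\hat Q(p''-l,p'-l)\big)\,dk\,dp''\,dl .
\]
In the moment of $X_QQ$, replace $l$ by $-l$, and then $(k,p'')$ by $(k-l,p''-l)$. The result is the same integral with $\phi(k-l)$ in place of $\phi(k)$. So the moment of $[X_Q,Q]$ equals $-\int v\cdot F_W(l)\mathcal G(l)\,dl$, where
\[
\mathcal G(l)=\iint\tr\big(g(k,q')\,g(k-\tfrac q2-l,q-q')\big)\,dk\,dq' .
\]
Again this vanishes for $v=0$. Interchanging the two factors under the trace shows that $\mathcal G(-q-l)=\mathcal G(l)$. For $v=q$, the moment thus equals
\[
-\frac12\int q\cdot\big(F_W(l)-F_W(l+q)\big)\mathcal G(l)\,dl .
\]
By \eqref{Flip} and the symmetry of $\mathcal G$, it is at most $C|q|^2\int|l|^{-2}|\mathcal G(l)|\,dl$. By \eqref{conv} and \eqref{emb}, this is bounded by the right side of \eqref{dirb}.

Hence the $\varrho$-moment of $\cN(g)$ vanishes, and its $j$-moment divided by $|q|^2$ has integral $O(\|g\|_Z^2)$ in $q$. \qed

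\end{document}
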